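# Holomorphic discs in flag varieties and non-displaceable tori in coadjoint orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the disc potential of a Lagrangian torus in every flag variety $G/P$ and show that it is Rietsch's superpotential for the Langlands dual group. It follows that every coadjoint orbit of a compact connected Lie group contains a non-displaceable Lagrangian torus. The proof is the same in all Lie types.

## 1. Introduction

A Lagrangian submanifold is *non-displaceable* if it meets its image under every Hamiltonian diffeomorphism. For a torus, this property is detected by the critical points of its *disc potential*, a Laurent polynomial counting holomorphic discs of Maslov index two. Mirror symmetry predicts that the disc potential is the superpotential of the mirror.

For flag varieties, Rietsch [R] constructed a mirror inside the Langlands dual group. Nishinou, Nohara and Ueda [NNU] obtained its superpotential from discs in type $\mathtt A$. Fang, Littelmann and Pabiniak used Newton–Okounkov bodies to treat the Gromov width in all types at once, and they suggested potential functions and non-displaceable Lagrangians as further applications [FLP, §7]. We solve these two problems.

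Let $G$ be a simply connected semisimple complex group. Let $P\supseteq B$ be a parabolic subgroup containing no simple factor of $G$, and put $X=G/P$ and $N=\dim X$. Let $w$ be the shortest element of $w_0W_P$, and fix a reduced word $(i_1,\dots,i_N)$ for $w$. The open cell $C=BwP/P$ has coordinates
$$(p_1,\dots,p_N)\longmapsto x_{i_1}(p_1)\bar s_{i_1}\cdots x_{i_N}(p_N)\bar s_{i_N}P .$$
(The Lie-theoretic notation is recalled in Section 3.) Its complement is the union of the Schubert divisors $S_i=\overline{Bs_iwP/P}$, for $i\in J=\{i;\ s_iw<w\}$. Consider the torus
$$L_R=\{|p_l|=\exp(R^l),\ l=1,\dots,N\}\subset C .$$
The coordinates identify $H_1(L_R)$ with $\mathbb Z^N$. The disc potential is
$$W=\sum_\beta n_\beta\, z^{\partial\beta}\prod_{i\in J}q_i^{S_i\cdot\beta}.$$
Here $\beta\in H_2(X,L_R)$ has Maslov index two, and $n_\beta$ counts the holomorphic discs in class $\beta$ through a generic point of $L_R$, with signs given by the standard spin structure.

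In the simply connected group $G^\vee$ with the dual root system, put $y^\vee(z)=y^\vee_{i_N}(z_N)\cdots y^\vee_{i_1}(z_1)$. Rietsch's superpotential in this chart is (see Remark 5.2)
$$F=z_1+\dots+z_N+\sum_{i\in J}q_i\,\phi_i,\qquad \phi_i=\frac{\Delta_{w^{-1}s_i\varpi_i^\vee}(y^\vee(z))}{\Delta_{w^{-1}\varpi_i^\vee}(y^\vee(z))}.\tag{1.1}$$
The denominators are monomials, and the numerators have nonnegative integer coefficients [BZ2, Theorem 5.8].

**Theorem 1.1.** *For large $R$, the torus $L_R$ is a monotone Lagrangian for a Kähler form in the class $c_1(X)$, and its disc potential is $W=F$.*

The Kähler classes of $X$ are the classes $\lambda=\sum\lambda_i[S_i]$ with all $\lambda_i>0$. Put
$$P_\lambda=\{u\in\mathbb R^N;\ \langle a,u\rangle+\textstyle\sum_i d_i\lambda_i\ge0\text{ for every monomial }q^dz^a\text{ of }F\}.$$

**Theorem 1.2.** *Let $\lambda$ be any Kähler class and let $u\in\operatorname{int}P_\lambda$. For large $R$, the torus $L_R$ is Lagrangian for a Kähler form in the class $\lambda$. Its potential function over the Novikov ring is $F$, evaluated at $z_l=\mathsf T^{u_l}e^{b_l}$ and $q_i=\mathsf T^{\lambda_i}$.*

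**Corollary 1.3.** *Every coadjoint orbit of a compact connected Lie group, with its Kostant–Kirillov–Souriau form, contains a non-displaceable Lagrangian torus.*

No rationality or regularity assumption on the orbit is needed.

**Example 1.4.** For $SL_3/B$ and the word $(1,2,1)$,
$$F=z_1+z_2+z_3+q_1\frac{z_1+z_3}{z_1z_2}+\frac{q_2}{z_3}.$$
The group $\mathrm{Spin}_5$ has two Grassmannians, the quadric $Q^3$ and $\mathbb P^3$. Their potentials are respectively
$$z_1+z_2+z_3+q\frac{z_1+z_3}{z_1z_2z_3}\qquad\text{and}\qquad z_1+z_2+z_3+q\frac{z_1+z_3}{z_1z_2^2z_3}.$$
The constant terms of $F^3$ and $F^4$, respectively, are $12q$ and $24q$. These are the first nontrivial terms of the regularized quantum periods, as [T] requires.

Section 2 reviews earlier work and explains the method. Sections 3 and 4 describe the coordinates and the tori. In Section 5 we prove Theorem 1.1 up to a wall-crossing statement, which is established in Section 6. Section 7 uses Newton–Okounkov bodies to deduce Theorem 1.2 and Corollary 1.3.

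## 2. Earlier work and methods for computing disc potentials

For toric manifolds, potentials and non-displaceable fibres were found by Cho and Oh [Cho, CO] and by Fukaya, Oh, Ohta and Ono [FOOO1]. For flag varieties, the closest results are the following.

- Nishinou, Nohara and Ueda [NNU] computed the potential of Gelfand–Tsetlin tori and proved Corollary 1.3 for the unitary group.
- Nohara and Ueda [NU] and Castronovo [Ca] studied further tori in Grassmannians.
- Cho, Kim, Lee and Park [CKLP] treated certain string polytopes in type $\mathtt A$, and Kim [Kim] treated quadrics.
- Cho, Kim, Kim and Park [CKKP] used cluster Newton–Okounkov bodies to construct and distinguish monotone tori.

Rietsch [R], Lam and Templier [LT] and Chow [Chow] related $F$ to quantum cohomology. Those theorems concern closed curves. To our knowledge, Theorem 1.1 and Corollary 1.3 were not known for general $G/P$.

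The method of [NNU] uses a toric degeneration whose limit has a small resolution. Without one, a degeneration controls the vertices of the Newton polytope of $W$, but gives no direct access to the other coefficients.

We never count the remaining discs. Moving the torus across a wall imposes a divisibility condition on $W$, by the mechanism of Auroux, Seidel, and Pascaleff and Tonkonog [Au, S, PT]. We show that these conditions, together with positivity of intersections, force the coefficient of $q_i$ to be a regular function on a Bruhat cell of $G^\vee$. It lies in a weight space of dimension one, which determines it up to a scalar. The idea that behaviour under mutation should characterize a mirror potential appears in [GHKK] and [CKPT].

## 3. Bruhat cells and root subgroups

In this section $w$ may be any Weyl group element whose reduced word contains every letter. We will apply the results both to $G$ and to $G^\vee$. The formulas are versions of the Chamber Ansatz and of the cluster structure in [BZ1, BFZ]; we prove them in the form we need.

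Write $c_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$, $x_i(p)=\exp(pe_i)$, $y_i(t)=\exp(tf_i)$ and $\bar s_i=x_i(-1)y_i(1)x_i(-1)$. For an extremal weight $\gamma=v\varpi_j$, put $v_\gamma=\bar v\,v_{\varpi_j}$. Let $\Delta_\gamma(g)$ be the coefficient of $v_\gamma$ in $g\,v_{\varpi_j}$. Set
$$w_l=s_{i_1}\cdots s_{i_l},\qquad g_l=x_{i_1}(p_1)\bar s_{i_1}\cdots x_{i_l}(p_l)\bar s_{i_l},\qquad A_{j,l}=\Delta_{\varpi_j}(g_l),\qquad A_l=A_{i_l,l}.$$
Since $x_i(p)\bar s_i$ fixes $v_{\varpi_j}$ for $j\ne i$, each $A_{j,l}$ is $1$ or one of the $A_k$.

Let $k^+$ and $k^-$ be the next and the previous position carrying the letter $i_k$. Call $k$ *inner* if $k^+$ exists, and *last* otherwise. We put $k^+=N+1$ if $k$ is last, and $A_{k^-}=1$ if $k^-$ does not exist. Then
$$A_l=A_{l^-}p_l+b_l,\qquad b_l=\Delta_{\varpi_{i_l}}(g_{l-1}\bar s_{i_l})\in\mathbb C[p_1,\dots,p_{l-1}].\tag{3.1}$$
Hence $\mathbb T=\{A_1\cdots A_N\ne0\}$ is an algebraic torus with coordinates $A_l$.

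On $\mathbb T$ we have $g_l\in y_{i_1}(t_1)\cdots y_{i_l}(t_l)B$, where
$$t_l=(A_{l^-}A_l)^{-1}\prod_{j\ne i_l}A_{j,l}^{-c_{j i_l}}.\tag{3.2}$$
Indeed, write $g_{l-1}=yhu\in U^-TU$ and $i=i_l$. Then $u\,x_i(p_l)\bar s_iB=x_i(p')\bar s_iB=y_i(1/p')B$ with $p'=A_l/A_{l^-}$, and moving $h$ past $y_i$ gives (3.2).

The $t_l$ are again monomial coordinates on $\mathbb T$. Since $g_l\in U\bar w_l$, we also have
$$A_l^{-1}=\Delta_{w_l\varpi_{i_l}}\big(y_{i_1}(t_1)\cdots y_{i_l}(t_l)\big).\tag{3.3}$$

Let $\nu_k$ denote the degree of a Laurent monomial in $A_k$. By (3.2),
$$\nu_k(t_l)=\begin{cases}-1&l\in\{k,k^+\},\\ -c_{i_ki_l}&k<l<k^+,\\ 0&\text{otherwise.}\end{cases}\tag{3.4}$$
For inner $k$, put $Y_k=t_{k^+}/t_k$ and $A_k'=(1+Y_k)/A_k$. The monomial $Y_k$ is $A_{k^+}^{-1}$ times a monomial in the $A_l$ with $l<k^+$ and $l\ne k$.

**Lemma 3.1.**

1. *The $A_l$ are pairwise non-associate irreducible polynomials.*
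2. *The ring $\mathcal R_k=\mathbb C[p][A_l^{-1};\ l\ne k]$ is generated by the $A_l^{\pm1}$ for $l\neq k$, by $A_k$ and, if $k$ is inner, by $A_k'$.*
3. *A Laurent polynomial $f$ lies in $\mathbb C[p]$ if and only if the following holds for all $k$ and all $e<0$. The component of $f$ of $\nu_k$-degree $e$ is divisible by $(1+Y_k)^{-e}$ if $k$ is inner, and is zero if $k$ is last.*

*Proof.* In $\mathcal R_k$ we can solve (3.1) for every $p_l$ except $p_{k^+}$. This proves (2) for last $k$.

Let $k$ be inner, and put $j=i_k$. Write $b_{k^+}=b^0+A_kb^1$, where $b^1$ is polynomial in $A_k$ and Laurent in the other $A_l$ with $l<k^+$, and $b^0$ does not involve $A_k$. By [FZ, Theorem 1.17], the equation $\Delta_{\varpi_j}(g)=0$ implies
$$\Delta_{s_j\varpi_j}(g)\,\Delta_{\varpi_j}(g\bar s_j)=-\prod_{i\ne j}\Delta_{\varpi_i}(g)^{-c_{ij}}.$$
Apply this on $\{A_k=0\}$ to $g=g_k$ and to $g=g_{k^+-1}$. The first factor is the same in both cases. The second factor is $-A_{k^-}$ in the first case and $b^0$ in the second. Therefore
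$$b^0=-A_{k^-}\prod_{i\ne j}(A_{i,k^+}/A_{i,k})^{-c_{ij}}=-A_{k^+}Y_k .$$
Now (3.1) gives $p_{k^+}=A_{k^+}A_k'-b^1$, which proves (2).

Since $b^0\ne0$, the polynomial $A_k$ does not divide $b_{k^+}$. So (1) follows from (3.1) by induction. By (1), we have $\mathbb C[p]=\bigcap_k\mathcal R_k$, and (3) follows from (2). ∎

Put $y(t)=y_{i_1}(t_1)\cdots y_{i_N}(t_N)$ and $A_l^\dagger=\Delta_{w_l\varpi_{i_l}}(y(t))$.

**Lemma 3.2.**

1. *If $\Delta_\gamma(y(t))\ne0$, it is a monomial times a polynomial in the $Y_k$ with constant term $1$.*
2. *We have $A_l^\dagger=A_l^{-1}F_l(Y)$ with $F_l(0)=1$. Setting all variables except $Y_k$ to zero turns $F_l$ into $1+Y_k$ if $l=k$, and into $1$ otherwise.*

*Proof.* Let $\gamma\in W\varpi$. Define
$$\gamma_0=\gamma,\qquad n^0_k=\max(0,-\langle\gamma_{k-1},\alpha_{i_k}^\vee\rangle),\qquad \gamma_k=\gamma_{k-1}+n_k^0\alpha_{i_k}.$$
The coefficient of $t^n$ in $\Delta_\gamma(y(t))$ is the coefficient of $v_\varpi$ in $e_{i_N}^{(n_N)}\cdots e_{i_1}^{(n_1)}v_\gamma$.

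The space $U(\mathfrak n^-)v_{\gamma_k}$ contains $v_{\gamma_{k-1}}$ and is stable under $e_{i_k}$. By induction, it contains $e_{i_k}^{(n_k)}\cdots e_{i_1}^{(n_1)}v_\gamma$. Suppose that $t^n$ occurs. Then $\gamma_N=\varpi$, and comparing weights gives
$$d_k:=\sum_{k'\le k,\ i_{k'}=i_k}(n^0_{k'}-n_{k'})\ge0,$$
with equality for last $k$. Thus $t^n=t^{n^0}\prod Y_k^{d_k}$. The coefficient of $t^{n^0}$ is $1$. This proves (1).

For $\gamma=w_l\varpi_{i_l}$ we have $n^0_k=0$ for $k>l$, and $t^{n^0}=A_l^{-1}$ by (3.3). Suppose that $t^{n^0}Y_k^d$ occurs with $d>0$, and put $j=i_k$. Then $k\le l$.

After $k$ steps the vector is $f_j^{(d)}v_{\gamma_k}$. The operators applied before step $k^+$ commute with $f_j$, so they produce $f_j^{(d)}v_{\gamma_{k^+-1}}$. This is nonzero only if $d\le\langle\gamma_{k^+-1},\alpha_j^\vee\rangle$. The right side is nonpositive if $k^+\le l$, and it equals $\delta_{j,i_l}$ if $k^+>l$. Hence $l=k$ and $d=1$. In that case the coefficient is $1$. ∎

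## 4. Monotone tori in the open cell

We return to the element $w$ of the introduction and identify $C$ with $BwB/B$. Put
$$X^\circ=\{A_k\ne0\text{ for all last }k\}\subset C .$$
The representative $g_N\in(U\cap wU^-w^{-1})\bar w$ of a point of $C$ does not depend on the reduced word. So neither $X^\circ$ nor the last $A_k$ depend on it. The same holds for the $U^-$-factor $y$ of $g_N$, which is regular on $X^\circ$. In particular $A_l^\dagger\in\mathcal O(X^\circ)$.

Let $D=X\setminus X^\circ$. Its components are the $S_i$ and the closures of $\{A_k=0\}$ for last $k$. This is the anticanonical divisor of [KLS], and we check this directly. By (3.1) and (3.2),
$$\Omega:=\frac{dp_1\wedge\dots\wedge dp_N}{\prod_{k\text{ last}}A_k}=\bigwedge_l d\log A_l=\pm\bigwedge_l d\log t_l .$$
The first expression depends on the word only up to a scalar.

For $i\in J$, choose a word beginning with $i$. The birational morphism $t\mapsto y(t)P$ maps $\{t_1=0\}$ dominantly to $S_i$. Hence
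$$\operatorname{ord}_{S_i}=\operatorname{ord}_{t_1=0}\qquad\text{for a word beginning with }i.\tag{4.1}$$
It follows that $\operatorname{div}\Omega=-D$.

### 4.1. Admissible tori

Normalize $d^c$ by $dd^c\log|f|^2=[\operatorname{div}f]$. A *Kähler weight* is a function $\varphi$ on $X^\circ$ such that $\varphi+\log|\sigma|^2$ extends smoothly for local equations $\sigma$ of $D$, and $dd^c\varphi$ extends to a Kähler form $\omega_\varphi$ on $X$.

Call a totally real $N$-torus $L\subset X^\circ$ *admissible* if the phase of $\Omega|_L$ is null-homotopic and $d^c\varphi|_L$ is exact for some Kähler weight $\varphi$. Then $L$ is Lagrangian, and
$$\omega_\varphi(\beta)=D\cdot\beta,\qquad \mu(\beta)=2D\cdot\beta .$$
So $L$ is monotone. We use the following standard facts [Oh, Cho, CO].

- The numbers $n_\beta$ are constant in smooth families of pairs $(L,\varphi)$. They do not depend on $\varphi$, since the possible weights form a convex set.
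- If $n_\beta\ne0$, then $\beta$ is represented by a disc that is holomorphic for the standard complex structure. This follows from Gromov compactness.
- Suppose that the holomorphic discs in class $\beta$ are exactly the discs $\{|\xi_1|\le1,\ \xi_2,\dots,\xi_N\text{ constant}\}$, in holomorphic coordinates with $L=\{|\xi_l|=1\}$. Then they are regular and $n_\beta=1$. We call such a family *standard*.

A holomorphic disc of Maslov index two meets exactly one component $E$ of $D$, and it does so once. Let $m$ be its boundary class, and write $m(f)$ for the winding number of $f$ along $m$. The argument principle gives
$$m(f)\ge\operatorname{ord}_E f\qquad\text{for }f\in\mathcal O(X^\circ)\text{ without zeros on }L.\tag{4.2}$$

The next lemma, in the spirit of [DS], supplies Kähler weights.

**Lemma 4.1.** *Let $K\subset O\Subset X^\circ$, with $K$ compact and $O$ open. Suppose that $f_1,\dots,f_s\in\mathcal O(X^\circ)$ satisfy*
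$$\min_{\partial O}\max_a|f_a|>\max_K\max_a|f_a| .$$
*If $\psi$ is strictly plurisubharmonic near $\overline O$, then some Kähler weight equals $\varepsilon\psi+c$ near $K$, with $\varepsilon>0$.*

*Proof.* Put $\varphi_1=\frac1k\log(\sum|f_a|^{2n}+\eta\sum|s_b|^2)$, where the $s_b$ form a basis of $H^0(X,kD)$. Choose $n$ large, then $k$ large, then $\eta>0$ small. Then $\varphi_1$ is a Kähler weight, and there is a constant $c$ with $\varphi_1<c$ on $K$ and $\varphi_1>c$ on $\partial O$. On $O$, replace $\varphi_1$ by a regularized maximum of $\varphi_1$ and $\varepsilon\psi+c$, with $\varepsilon$ small. ∎

### 4.2. Model tori

For a positive real point $r\in\mathbb T$, put $\Pi_r(\rho)=\{|\log|A_l/A_l(r)||<\rho\text{ for all }l\}$. Fix small constants $\eta,\delta_0>0$. A *model torus* is a set
$$L=\{\log|A_l/A_l(r)|+\operatorname{Re}h_l=0\text{ for all }l\}\subset\Pi_r(2),$$
where $Y_k(r)\le\delta_0$ for all inner $k$, and the $h_l$ are holomorphic on $\Pi_r(2)$ with $|h_l|\le\eta$. By the Cauchy estimates, $L$ is a totally real torus close to $\{|A_l|=A_l(r)\}$.

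**Proposition 4.2.** *All model tori are admissible and have the same numbers $n_\beta$. For large $R$, the torus $L_R$ is a model torus.*

*Proof.* Apply Lemma 4.1 with $K=\overline{\Pi_r(1/2)}$, $O=\Pi_r(1)$ and
$$\psi=\sum_l(\log|A_l/A_l(r)|+\operatorname{Re}h_l)^2 .$$
Use the functions $A_l/A_l(r)$ and $A_l(r)A_l^\dagger$. By Lemma 3.2, the latter is close to $A_l(r)/A_l$, so the hypothesis holds. Since $d^c\psi$ vanishes along $L$, the torus is admissible. The construction is locally smooth in $(r,h)$, and these parameters form a connected set. This proves the first claim.

Define $r$ by $(A_l/A_{l^-})(r)=\exp(R^l)$. As $R\to\infty$, all $Y_k(r)$ tend to $0$, and $b_l/A_l\to0$ on $\Pi_r(2)$. Since $p_l=(A_l/A_{l^-})(1-b_l/A_l)$, the second claim follows. ∎

We identify the first homology of every model torus with $\mathsf N=H_1(\mathbb T)$. The coordinate circles of $L_R$ give the basis $m_l$ dual to the monomials $A_l/A_{l^-}$. Thus $z_l=z^{m_l}$, and $m_l$ is the sum of the $\nu_k$ with $k\ge l$ and $i_k=i_l$. In particular $z^{\nu_k}=z_k/z_{k^+}$ for inner $k$. From (3.4) we obtain
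$$m_l(t_k)=\begin{cases}-c_{i_li_k}&l<k,\\-1&l=k,\\0&l>k,\end{cases}\qquad\qquad m_l(Y_k)=\begin{cases}-1&l\in\{k,k^+\},\\-c_{i_li_k}&k<l<k^+,\\0&\text{otherwise.}\end{cases}\tag{4.3}$$
The second formula is (3.4) with the Cartan matrix transposed. This is where the Langlands dual group enters.

## 5. The proof of the main result

We need one further ingredient, whose proof is postponed to Section 6.

**Proposition 5.1.** *Let $k$ be inner. Let $W^{(e)}$ be the sum of the terms $z^m$ of $W|_{q=1}$ with $m(Y_k)=e$. There are signs $\epsilon,\sigma\in\{\pm1\}$ such that $W^{(e)}$ is divisible by $(1+\epsilon z_k/z_{k^+})^{|e|}$ whenever $\sigma e<0$.*

*Proof of Theorem 1.1.* Monotonicity was proved in Proposition 4.2. Since a disc of Maslov index two meets $D$ once, we can write $W=W_0+\sum_{i\in J}q_iW_i$.

**Step 1. Discs in the cell.** The discs counted by $W_0$ lie in $C=\mathbb C^N$. For the product torus $L_R$ they form the $N$ standard families. Hence $W_0=z_1+\dots+z_N$.

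**Step 2. Weights.** Give $z_l$ the weight $\alpha_{i_l}^\vee$. If $k$ is the last position with letter $j$, then the coefficient of $\alpha_j^\vee$ in the weight of $z^m$ is $m(A_k)$.

Let $z^m$ occur in $W_i$. Since $A_k$ is a unit on $X^\circ$, (4.2) gives $m(A_k)=\operatorname{ord}_{S_i}A_k$. For a word beginning with $i$, the exponent of $t_1$ in $A_k^{-1}$ is $-\langle w\varpi_j,\alpha_i^\vee\rangle$, by the proof of Lemma 3.2. So (4.1) gives $m(A_k)=\langle\varpi_j,w^{-1}\alpha_i^\vee\rangle$. Therefore $W_i$ is homogeneous of weight $w^{-1}\alpha_i^\vee$.

These weights are distinct negative coroots, the weights in $W_0$ are positive, and $z_k/z_{k^+}$ has weight zero. Hence Proposition 5.1 holds separately for $W_0$ and for each $W_i$, with the same signs.

**Step 3. The signs.** The word is reduced, so some $l$ with $k<l<k^+$ has $c_{i_li_k}\ne0$. By (4.3), $W_0$ has a nonzero component with $e>0$, and this component involves neither $z_k$ nor $z_{k^+}$. It is therefore not divisible by $1+\epsilon z_k/z_{k^+}$, which forces $\sigma=1$. The component with $e=-1$ is $z_k+z_{k^+}$, which forces $\epsilon=1$.

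**Step 4. $W_i$ is regular on the dual cell.** Apply Section 3 to $G^\vee$ and the word $(i_N,\dots,i_1)$ for $w^{-1}$, with $(z_N,\dots,z_1)$ in the role of the $t$-coordinates. Denote the cell coordinates by $p^\vee$. We check the conditions of Lemma 3.1(3) for $W_i$.

The inner positions of the reversed word correspond to the pairs $k<k^+$. The associated $Y$-variable is $z_k/z_{k^+}$. By (3.4) and (4.3), the associated degree of $z^m$ is $m(Y_k)$. So the required divisibility is Proposition 5.1 with $\epsilon=\sigma=1$.

The last positions of the reversed word correspond to the first occurrences $k$ of the letters $j$. The associated degree of $z^m$ is $m(t_k)$, again by (3.4) and (4.3). Consider the function
$$f=\Delta_{s_j\varpi_j}(y)=\sum_{i_l=j}t_l .$$
It is regular on $X^\circ$ and independent of the word, so $\operatorname{ord}_{S_i}f\ge0$ by (4.1). On a model torus with all $Y$-variables small, its first term $t_k$ dominates. By (4.2), every exponent $m$ of $W_i$ satisfies $m(t_k)=m(f)\ge0$.

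We conclude that $W_i\in\mathbb C[p^\vee]$.

**Step 5. Uniqueness.** The weights of the $p^\vee_l$ are the negatives of the positive coroots outside the Levi subgroup of $P$. Define the *level* of a weight as the sum of its coefficients at the simple coroots outside this Levi subgroup. Every $p_l^\vee$ has level at most $-1$. The weight $w^{-1}\alpha_i^\vee=w_Pw_0\alpha_i^\vee$ has level exactly $-1$. So the polynomials of this weight are the multiples of a single coordinate.

Let $g^\vee$ be the analogue of $g_N$ for the reversed word. By (3.3), $\phi_i=\Delta_{w^{-1}s_i\varpi_i^\vee}(g^\vee)$. This is a polynomial in $p^\vee$ of weight $w^{-1}\alpha_i^\vee$, and it is nonzero because $w^{-1}s_i<w^{-1}$. Hence $W_i=c_i\phi_i$ for a constant $c_i$.

**Step 6. The constant.** Define $v\in\mathsf N$ by $v(A_l)=\operatorname{ord}_{S_i}A_l$. By (4.2), every exponent $m$ of $W_i$ satisfies $m(A_l)\ge v(A_l)$, with equality for last $l$. Thus $W_i$ is $z^v$ times a polynomial in the $z_k/z_{k^+}$. By Lemma 3.2(1), $\phi_i$ is a monomial times a polynomial in the same variables with constant term $1$. So it suffices to show that $z^v$ has coefficient $1$ in $W_i$.

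The form $\Omega=\bigwedge d\log A_l$ has a simple pole along $S_i$. A divisorial valuation of log discrepancy zero for a toric pair is toric. Hence $v$ is primitive and $\operatorname{ord}_{S_i}$ is the toric valuation defined by $v$.

Let $\mathbb T\cup O_v\cong\mathbb C\times(\mathbb C^*)^{N-1}$ be the toric variety of the ray through $v$. After removing from $O_v$ the zeros of some Laurent polynomial, it embeds as an open subset of $X$. Choose $r$ far out on a generic logarithmic ray along which all $Y_k$ tend to zero. Then one monomial of that Laurent polynomial dominates on the image of $L=\{|A_l|=A_l(r)\}$ in $O_v$. So the discs $\zeta\mapsto\zeta^v\cdot x$, for $x\in L$, lie in this open subset of $X$. They form a standard family meeting $S_i$ once.

Conversely, let $u$ be a holomorphic disc in the same class, parametrized so that $u(0)\in S_i$. The function $\zeta^{-v(A_l)}A_l(u(\zeta))$ is holomorphic. On the boundary it has constant modulus and winding number zero, so it is constant. Thus $u$ belongs to the standard family, and $c_i=1$. ∎

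**Remark 5.2.** We compare (1.1) with Rietsch's definition, up to interchanging the two opposite Borel subgroups. Work in $G^\vee$ and put $\dot w=(\overline{w^{-1}})^{-1}$. For $y\in U^-\cap Bw^{-1}B$, there is a unique $y'\in U^-\cap wUw^{-1}$ with $y'\dot wy\in B$. The superpotential of [R], which is also the decoration of [BK], is $\sum_j\chi_j(y)+\sum_{i\in J}q_i\chi_i(y')$. Here the $\chi_j$ are the simple root coordinates on $U^-$.

For $y=y^\vee(z)$, the first sum is $\sum z_l$, and $y'=(\dot wg^\vee)^{-1}$. Take a word for $w^{-1}$ ending in $i$. Since $\bar s_i^{-1}x_i(p)\bar s_i=y_i(-p)$, the function $\chi_i(y')$ is the last cell coordinate. By Step 5, $\phi_i$ is a multiple of this coordinate. Setting the other coordinates to zero shows that the multiple is $1$.

## 6. Crossing a wall

We now prove Proposition 5.1. Fix an inner $k$, and write $A=A_k$, $A'=A'_k$ and $Y=Y_k$.

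### 6.1. The local model

By Lemma 3.1(2), $M=\operatorname{Spec}\mathcal R_k$ is an open subset of $X^\circ$. Complete $Y$ to a basis $Y,\zeta_1,\dots,\zeta_{N-2}$ of the monomials in the $A_l$ with $l\ne k$. Then
$$M=\{AA'=1+Y,\ Y\ne0\}\times(\mathbb C^*)^{N-2}.$$
Equip $M$ with the strictly plurisubharmonic exhaustion
$$\psi=|A|^2+|A'|^2+(\log|Y|-c)^2+\sum(\log|\zeta_a|)^2 .$$
For an embedded loop $\gamma\subset\mathbb C^*\setminus\{-1\}$ around $0$, put
$$T_\gamma=\{|A|=|A'|,\ Y\in\gamma,\ |\zeta_a|=1\}.$$
This is a Lagrangian torus on which the phase of $\Omega$ is null-homotopic.

On $\{|A|=|A'|,\ |\zeta_a|=1\}$, the form $d^c\psi$ is pulled back from a one-form $\theta$ on the $Y$-plane. So $T_\gamma$ is exact if and only if $\int_\gamma\theta=0$. The area form $d\theta$ has finite mass near $-1$ and infinite mass near $0$.

Let $\gamma_0=\{|Y|=\delta\}$ with $\delta$ small, and choose $c$ so that $T_0=T_{\gamma_0}$ is exact. Push one arc of $\gamma_0$ outward past $-1$, and push the complementary arc inward until the areas balance. We obtain a loop $\gamma_1$ that encloses $-1$, meets $\gamma_0$ transversally in two points, and gives an exact torus $T_1=T_{\gamma_1}$.

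These are the Chekanov and Clifford tori, multiplied by $(S^1)^{N-2}$. Their Floer cohomology is computed in [S, Lecture 11] and [PT]; see also [Au]. Combined with the Künneth formula, the result is the following.

> There are an identification $H_1(T_1)\cong H_1(T_0)=\mathsf N$, signs $\epsilon,\sigma$, and a character $\chi:\mathsf N\to\{\pm1\}$ with this property. Rank one local systems $\rho_0,\rho_1$ satisfy $HF_M((T_0,\rho_0),(T_1,\rho_1))\ne0$ whenever $1+\epsilon\rho_0(\nu_k)\neq0$ and
> $$\rho_1(m)=\chi(m)\,\rho_0(m)\,(1+\epsilon\rho_0(\nu_k))^{-\sigma\,m(Y)}\qquad\text{for all }m.\tag{6.1}$$

The two summands of $1+\epsilon\rho_0(\nu_k)$ come from the two families of strips over the bigon containing $-1$. We have left the signs unspecified, since Step 3 above determines them.

### 6.2. Placing the model in $X$

Let $K=\{\psi\le\kappa\}$ contain both tori in its interior. The subtorus $\{Y=1\}\subset\mathbb T$ acts on $M$. The $Y$-variables are independent monomials, so we can choose positive elements $s$ of this subtorus with $Y_l(s)\to0$ for all inner $l\ne k$.

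Pull back the functions $A_l/A_l(s)$ and $A_l(s)A_l^\dagger$ by the action of $s$. Decompose them into eigenfunctions and use Lemma 3.2(2). Uniformly on compact subsets of $M$, they converge to
$$A_l\quad(\text{all }l),\qquad A_l^{-1}\quad(l\ne k),\qquad A'.$$
These limits generate $\mathcal R_k$, so they define a proper map on $M$. For $s$ sufficiently far out, Lemma 4.1 therefore applies to $sK$. It gives a Kähler weight equal to $\varepsilon\,\psi\circ s^{-1}+\text{const}$ near $sK$. Both $sT_0$ and $sT_1$ are admissible for this weight.

On $sT_0$ we have $|A/A(s)|=|1+Y|^{1/2}$, and the other $|A_l|$ are constant. If $\delta$ was chosen small enough, $sT_0$ is thus a model torus, with $h_k=-\frac12\log(1+Y)$. Its potential is $W$.

### 6.3. Comparing the potentials

Let $W'$ be the potential of $sT_1$, and set $q=1$. We claim that (6.1) implies $W(\rho_0)=W'(\rho_1)$. This is the local-to-global principle of [PT], whose proof we recall.

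Form the monotone Floer complex of the two tori in $X$, with all perturbations supported in the interior of $sK$. Write its differential as $\partial=\partial_0+\partial_1+\cdots$, where $\partial_j$ counts strips with intersection number $j$ with $D$. The tori are graded by $\Omega$, and $\partial_j$ has degree $1-2j$. By [Oh],
$$\partial^2=\pm\big(W(\rho_0)-W'(\rho_1)\big)\operatorname{id}.$$
Hence $\partial_0^2=0$ and $\partial_0\partial_1+\partial_1\partial_0=\pm(W(\rho_0)-W'(\rho_1))\operatorname{id}$.

The strips counted by $\partial_0$ avoid $D$. By the integrated maximum principle [AS, Lemma 7.2], they stay in $sK$. So the cohomology of $\partial_0$ is the nonzero group $HF_M$. If $W(\rho_0)\ne W'(\rho_1)$, then $\partial_1$ would give a contracting homotopy for $\partial_0$. This proves the claim.

Now substitute (6.1) into $W'$. Since $\nu_k(Y)=0$, the substitution preserves the grading by $e=m(Y)$. We obtain
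$$W^{(e)}=(1+\epsilon z^{\nu_k})^{-\sigma e}\,V_e$$
with Laurent polynomials $V_e$. As $z^{\nu_k}=z_k/z_{k^+}$, this proves Proposition 5.1. ∎

## 7. Newton–Okounkov bodies and non-displaceable tori

For an integral Kähler class $\lambda$, the sections of $\mathcal O(\sum\lambda_iS_i)$ are polynomials in $p$. Take their highest exponents in the right lexicographic order. Let $\Gamma_\lambda$ be the resulting graded monoid and $\Delta_\lambda$ its Newton–Okounkov body. We extend $\Delta_\lambda$ to rational $\lambda$ by scaling.

After translation by $\bar w^{-1}$, the $p_l$ are, up to sign, the root subgroup coordinates for the roots $s_{i_N}\cdots s_{i_{l+1}}\alpha_{i_l}$. This enumeration is induced by a reduced decomposition, and our exponents are the essential tuples of [FLP, §5]. By the theorem of [FFL] recalled there, $\Gamma_\lambda$ is finitely generated and saturated.

The first lemma is a version of Kaveh's construction [K].

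**Lemma 7.1.** *Let $\lambda$ be rational and $u\in\operatorname{int}\Delta_\lambda$. For large $R$, the torus $L_R$ is Lagrangian for a Kähler form $\omega$ in the class $\lambda$ with*
$$\omega(\beta)=\langle\partial\beta,u\rangle+\sum_i\lambda_i\,S_i\cdot\beta .\tag{7.1}$$

*Proof.* For sufficiently divisible $k$, choose a basis $f_a$ of the sections of $k\lambda$ with leading terms $p^{n_a}$, such that $ku$ is interior to the convex hull of the $n_a$. Choose $c_a>0$ with $\sum c_a=1$ and $\sum c_an_a=ku$. With $\rho_l=\exp(R^l)$, the function
$$\varphi_R=\tfrac1k\log\sum c_a|f_a/\rho^{n_a}|^2$$
defines a Kähler form in the class $\lambda$.

In the coordinates $p_l/\rho_l$ near the unit torus, $\varphi_R$ converges smoothly to the strictly plurisubharmonic function $\varphi_\infty=\frac1k\log\sum c_a|(p/\rho)^{n_a}|^2$. For large $R$, a cutoff replaces $\varphi_R$ by $\varphi_\infty$ near $L_R$ while keeping the form Kähler. Then $d^c\varphi_\infty|_{L_R}=\sum u_l\,d\arg p_l/2\pi$, and Stokes' theorem gives (7.1). ∎

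The next statement is known algebraically in many cases; see [BZ2, BK, RW]. We derive it from the disc count.

**Proposition 7.2.** *For rational $\lambda$ we have $\Delta_\lambda=P_\lambda$.*

*Proof.* Holomorphic discs have positive area. So Theorem 1.1 and (7.1) give $\Delta_\lambda\subset P_\lambda$.

For the converse, scale $\lambda$ so that $\Gamma_\lambda$ is generated in degree one. Let $f_a$ be a basis of sections whose leading terms $p^{n_a}$ run through the lattice points of $\Delta_\lambda$. Fix a facet with inequality $\langle m,u\rangle+c\ge0$, where $m$ is primitive. We show that this is one of the inequalities defining $P_\lambda$. After further scaling, the lattice points of the facet affinely generate its lattice, and some $n_{a_1}$ has height one above it. Fix $n_{a_0}$ on the facet.

Fix a large integer $R$, and put $\rho_l=\tau^{-R^l}$. The images $X_\tau$ of $X$ under the sections $f_a/\rho^{n_a}$ form a flat family. Its limit $X_0$ at $\tau=0$ is the normal toric variety of $\Delta_\lambda$ [An].

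The locus in $X_0$ where all homogeneous coordinates belonging to the facet are nonzero is $\mathbb C\times(\mathbb C^*)^{N-1}$. It has coordinates $\xi_1,\dots,\xi_N$, where $\xi_1$ is the ratio of the homogeneous coordinates $a_1$ and $a_0$, and the others are Laurent monomials in the facet coordinates. The family is smooth along this locus. So for small $\tau$, the $\xi_l$ are coordinates on the part of $X_\tau$ near the compact set
$$Q=\{|\xi_1|\le1,\ |\xi_2|=\dots=|\xi_N|=1\}\subset X_0 .$$
The torus $\{|\xi_l|=1\}$ in this chart is a model torus, by the estimates used in Proposition 4.2. Let $\beta$ be the class of its standard discs $\{|\xi_1|\le1\}$. Then $\partial\beta=m$.

On any holomorphic disc in class $\beta$, the section $f_a$ has $\langle m,n_a\rangle+\sum\lambda_iS_i\cdot\beta$ zeros. The section $f_{a_0}$ has none on a standard disc, so $\sum\lambda_iS_i\cdot\beta=c$. Consequently no facet section vanishes on any holomorphic disc in class $\beta$.

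Apply the maximum principle to the ratios of the homogeneous coordinates to the coordinate $a_0$. Along such a disc, all ratios have modulus at most $1+o(1)$, and the facet ratios have modulus $1+o(1)$. So for small $\tau$ the disc lies in our chart near $Q$, and it is standard. Hence $n_\beta=1$, and the facet inequality is a defining inequality of $P_\lambda$. ∎

*Proof of Theorem 1.2.* The pair $(\lambda,u)$ lies in the open cone defined by $\lambda_i>0$ and by the strict inequalities of $P_\lambda$. It is therefore a convex combination of rational points of this cone. By Proposition 7.2, Lemma 7.1 applies to each of them, with a common large $R$. The same convex combination of the Kähler forms makes $L_R$ Lagrangian and satisfies (7.1).

For the standard complex structure, every nonconstant disc on $L_R$ has Maslov index at least two, because $L_R$ is admissible. Every nonconstant sphere has positive Chern number. Under these conditions, all classes $b\in H^1(L_R;\Lambda_0)$ are weak bounding cochains, and the potential function is
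$$\sum_{\mu(\beta)=2}n_\beta\,\mathsf T^{\omega(\beta)}e^{\langle b,\partial\beta\rangle}$$
by [FOOO2, Appendix 1]. The $n_\beta$ can be computed with a small perturbation of the complex structure, which is tamed both by $\omega$ and by the monotone form. So they are the numbers of Theorem 1.1, and (7.1) gives the formula. ∎

*Proof of Corollary 1.3.* By Moser's theorem, a coadjoint orbit of positive dimension is symplectomorphic to some $X=G/P$ with any Kähler form in the corresponding class $\lambda$. A Lagrangian torus whose potential function has a critical point in $H^1(L;\Lambda_0)$ is non-displaceable [FOOO2, Theorem 2.3]. We use the positive critical point studied by Judd and Rietsch [JR].

By Proposition 7.2, $P_\lambda$ is bounded. So the origin is interior to the Newton polytope of $F$. Over $\mathbb R$, a Laurent polynomial with this Newton polytope and positive coefficients attains a minimum on the positive orthant. By Tarski's principle, the same holds over the real Novikov field, which is real closed. Let $z^*$ be such a minimum of $F$, with $q_i=\mathsf T^{\lambda_i}$. It is a critical point.

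The polytope $P_\lambda$ has an interior point $u_0$, for example any small positive vector. We have $0<F(z^*)\le F(\mathsf T^{u_0})$, and the right side has positive valuation. All terms of $F(z^*)$ are positive, so each of them has positive valuation. This says that $u=\operatorname{val}z^*$ lies in $\operatorname{int}P_\lambda$.

Write $z_l^*=\mathsf T^{u_l}e^{b_l}$ with $b_l\in\Lambda_0$. Then $b$ is a critical point of the potential function of the torus given by Theorem 1.2 for this $u$. That torus is non-displaceable. ∎
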